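\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{say}[theorem]{}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\D}{\mathcal D}
\newcommand{\tS}{\tilde\Sigma}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{Non-orientable stable minimal surfaces in Euclidean space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $\R^n$ contains a complete, stable, non-orientable immersed minimal surface of finite topological type if and only if $n\geq5$. In $\R^4$ we exclude all such surfaces of finite genus with countably many ends, with no assumption on curvature, area growth or conformal type. When the total curvature is finite we also bound the Morse index from below in terms of the ends. We give two explicit complete stable M\"obius bands: one in $\R^5$, and one in $\R^6$ which is properly embedded and has finite total curvature.
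\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ be a connected surface without boundary and let $F:\Sigma\to\R^n$ be a minimal immersion. Branch points are not allowed. The second variation of area is a quadratic form $Q$ on compactly supported normal fields. The \emph{index} $\Ind(F)$ is the supremum of the dimensions of the spaces on which $Q$ is negative definite, and $F$ is \emph{stable} if $\Ind(F)=0$.

A complete orientable stable minimal surface in $\R^3$ is a plane \cite{dCP,FCS,Po}. In $\R^4$, Micallef \cite{Mi} proved that a complete oriented parabolic stable minimal surface is holomorphic for some orthogonal complex structure. The recent preprint \cite{R4} removes parabolicity from this theorem and shows that the dimension is optimal. Non-holomorphic oriented examples of finite total curvature in high dimension are due to Arezzo, Micallef and Pirola \cite{AMP}. See \cite{LW,ST} for other recent results on holomorphicity.

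The non-orientable case does not reduce to the orientable one, since stability need not pass to the orientation cover. Already in $\R^3$ it required separate arguments. Ross \cite{Ross} excluded non-orientable surfaces of finite total curvature, and Ros \cite{Ros} excluded all complete ones. Both statements fail if one allows branch points or replaces $\R^3$ by a flat torus, see \cite{Ros}. In $\R^4$, Micallef's variations are obtained by rotating the normal part of a constant vector through a right angle. They do not exist on a non-orientable surface. This leaves the following problem.

\begin{question}
For which $n$ does $\R^n$ contain a complete stable non-orientable minimal surface?
\end{question}

We answer it for surfaces of finite topological type, that is, closed surfaces with finitely many points removed.

\begin{theorem}\label{main}
A complete stable minimal immersion in $\R^n$ of a non-orientable surface of finite topological type exists if and only if $n\geq5$.
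\end{theorem}

Let us outline the argument in $\R^4$. Identify $\R^4$ with the quaternions $\HH$. A map $X:\Sigma\to\HH$ gives four variations $X,iX,jX,kX$, and no orientation is needed to define them. The sum of their second variations is $2\int|\D X|^2$, where $\D$ is an operator of Dirac type. The solutions of $\D X=0$ are the holomorphic sections of a line bundle $L$ on the orientation cover. The mirror image of $F$ gives a second line bundle $L'$, and there is a multiplication which identifies $L\otimes L'$ with the canonical bundle.

If the total curvature is finite, the index bounds the number of holomorphic sections of $L$ and of $L'$ on the compactification. Comparing with Riemann--Roch gives the next result.

\begin{theorem}\label{index}
Let $F:\Sigma\to\R^4$ be a complete non-orientable minimal immersion of finite total curvature, with ends of multiplicities $m_1,\dots,m_r$. Then
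\[
\Ind(F)\ \geq\ \frac12\sum_{j=1}^r(m_j+1)-1\ >\ 0 .
\]
\end{theorem}

In general, stability produces by duality meromorphic sections of $L$ and $L'$ which are square integrable at infinity. Their product is a $1$-form which is integrable at infinity, and by completeness this controls the ends. Our results in full are as follows.

\begin{theorem}\label{precise}
\begin{enumerate}
\item Let $F:\Sigma\to\R^4$ be a complete minimal immersion of a non-orientable surface of finite genus. If $\Sigma$ has at most countably many ends, or is parabolic, then $F$ is unstable.
\item There is a complete stable minimal immersion of the M\"obius band in $\R^5$.
\item The map
\[
(t,\theta)\longmapsto\Big(e^{i\theta}\sinh t,\ \tfrac1{\sqrt2}e^{2i\theta}\cosh2t,\ \tfrac13e^{3i\theta}\sinh3t\Big)\in\C^3
\]
parametrizes a properly embedded stable minimal M\"obius band of finite total curvature in $\R^6$.
\end{enumerate}
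\end{theorem}

The inclusion $\R^n\subset\R^{n+1}$ preserves stability, so Theorem \ref{main} follows from (1) and (2). We know of no earlier complete stable non-orientable immersed example in any $\R^n$. Two points remain open here. We do not treat the surfaces of infinite topological type in $\R^4$ not covered by (1), and we do not know whether $\R^5$ contains an example of finite total curvature.

Several ideas come from earlier work. Averaging the second variation in dimension four goes back to \cite{Mi,MW}. Counting holomorphic objects on the orientation cover, and analysing the case of equality, follows \cite{Ross,Ros}. Index bounds in $\R^3$ involving the multiplicities of the ends are in \cite{CM}. The quaternionic formalism is that of \cite{BFLPP}.

The example in $\R^5$ uses the twistor lift of the Veronese surface, see \cite{Bry}. It is made complete by a holomorphic weight, a device used for stable discs in \cite{R4}. The weight is a gap series, as in Brito's version \cite{Br} of the construction of Jorge and Xavier \cite{JX}. The example in $\R^6$ is a relative of de Oliveira's M\"obius band in $\R^4$ \cite{Ol}. Its stability is checked by comparing area with energy, in the spirit of \cite{EM}.

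The paper is organized as follows.

In section 2 we introduce $\D$ and the bundles $L,L'$.

In section 3 we prove Theorem \ref{index}.

In section 4 we prove Theorem \ref{precise} (1).

In section 5 we describe the two examples. An elementary inequality needed for the second one is proved in the appendix.

\section{The second variation in $\R^4$}

\begin{say}
Let $F:\Sigma\to\R^n$ be a minimal immersion. Let $e_1,e_2$ be a local orthonormal tangent frame, viewed as a pair of vectors of $\R^n$. For a map $Y$ on $\Sigma$ set $Y_s=dY(e_s)$. The superscripts $T$ and $N$ denote tangential and normal parts. For $Y\in C_c^\infty(\Sigma,\R^n)$, the second derivative of the area of $F+\varepsilon Y$ at $\varepsilon=0$ is $Q(Y)=\int q(dY)\,dA$, where
\begin{equation}\label{q}
q(dY)=|Y_1^N|^2+|Y_2^N|^2+2\big(\la Y_1,e_1\ra\la Y_2,e_2\ra-\la Y_1,e_2\ra\la Y_2,e_1\ra\big).
\end{equation}
See \cite[\S9]{Si}. Since $F$ is minimal, $Q(Y)$ depends only on $V=Y^N$, and
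\begin{equation}\label{QV}
Q(V)=\int\big(|(dV)^N|^2-|(dV)^T|^2\big)\,dA .
\end{equation}
The associated bilinear form $Q(Y,W)$ makes sense as soon as one argument has compact support.
\end{say}

\begin{say}
In sections 2--4 we take $\R^4=\HH$, with $\la x,y\ra=\re(x\bar y)$. For $X:\Sigma\to\HH$ set
\[
\D X=X_1\bar e_1+X_2\bar e_2,\qquad \D'X=X_1e_1+X_2e_2 .
\]
These operators do not depend on the frame. They are elliptic and commute with left multiplication by constant quaternions. The operator $\D'$ is the operator $\D$ of the congruent immersion $\bar F$. Hence every statement below has a counterpart with $\D$ and $\D'$ exchanged. Since $\Delta F=0$, integration by parts gives
\begin{equation}\label{adj}
\int\la\D X,U\ra\,dA=-\int\la X,\D'U\ra\,dA\qquad\text{for }X\in C_c^\infty(\Sigma,\HH).
\end{equation}
\end{say}

\begin{lemma}\label{sum}
For every $X\in C_c^\infty(\Sigma,\HH)$,
\[
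\sum_{a\in\{1,i,j,k\}}Q(aX)=2\int|\D X|^2\,dA .
\]
\end{lemma}

\begin{proof}
For $x,y,u,v\in\HH$ we have $\la ax,u\ra=\la\bar a,x\bar u\ra$, so
\[
\sum_a\la ax,u\ra\la ay,v\ra=\la x\bar u,y\bar v\ra .
\]
Applying this to \eqref{q} we get
\[
\sum_aq(a\,dX)=2|X_1|^2+2|X_2|^2+2\la X_1\bar e_1,X_2\bar e_2\ra-2\la X_1\bar e_2,X_2\bar e_1\ra .
\]
The last two inner products are opposite, because $\bar e_2e_1=-\bar e_1e_2$. So the right hand side is $2|\D X|^2$.
\end{proof}

On an oriented open set choose the frame positive and put
\[
G=e_2\bar e_1,\qquad G'=\bar e_1e_2 .
\]
These unit imaginary quaternions are the two components of the Gauss map. They depend only on the orientation and change sign with it. The equation $\D Y=0$ is equivalent to $Y_2=-Y_1G'$. We write $dG\wedge dY=(G_1Y_2-G_2Y_1)\,dA$.

\begin{lemma}\label{jacobi}
There is a constant $C$ such that for all smooth $Y,W:\Sigma\to\HH$, with $W$ compactly supported in an oriented open set,
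\[
\Big|\,Q(Y,W)-\int\la dG\wedge dY,W\ra\Big|\leq C\int|\D Y|\,|dW|\,dA .
\]
\end{lemma}

\begin{proof}
Polarizing \eqref{q} gives $Q(Y,W)=\int(\la P_1,W_1\ra+\la P_2,W_2\ra)\,dA$, where
\begin{align*}
P_1&=Y_1^N+\la Y_2,e_2\ra e_1-\la Y_2,e_1\ra e_2,\\
P_2&=Y_2^N+\la Y_1,e_1\ra e_2-\la Y_1,e_2\ra e_1 .
\end{align*}
Suppose that $Y_2=-Y_1G'$ at a point. Right multiplication by $G'$ is orthogonal and maps $e_1$ to $e_2$ and $e_2$ to $-e_1$. It follows that $P_s=Y_s^N-Y_s^T$. The map $v\mapsto GvG'$ is $-1$ on the tangent plane and $+1$ on the normal plane. Hence $P_s=GY_sG'$, that is, $P_1=-GY_2$ and $P_2=GY_1$.

Thus the linear expressions $P_1+GY_2$ and $P_2-GY_1$ in $dY$ vanish whenever $\D Y$ does. So they are bounded by a constant times $|\D Y|$. Finally, Stokes' theorem gives
\[
\int\big(\la GY_1,W_2\ra-\la GY_2,W_1\ra\big)\,dA=\int\la dG\wedge dY,W\ra .\qedhere
\]
\end{proof}

\begin{lemma}\label{inj}
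Let $\xi$ be an $\HH$-valued covector at a point where $dG$ has rank two. If $dG\wedge a\xi=0$ for $a=1,i,j,k$, then $\xi=0$.
\end{lemma}

\begin{proof}
By linearity $G_1a\xi_2=G_2a\xi_1$ for all $a\in\HH$. If $\xi_1\neq0$, then $a^{-1}(G_1^{-1}G_2)a=\xi_2\xi_1^{-1}$ for all $a\neq0$. Then $G_1^{-1}G_2$ is central, hence real, contradicting the assumption on the rank. So $\xi_1=0$, and then $\xi_2=0$.
\end{proof}

\begin{say}\label{bundles}
Assume from now until the end of section 4 that $\Sigma$ is non-orientable. Its orientation cover $\tS$ is a connected Riemann surface with an antiholomorphic deck involution $I$. Write the metric as $\lambda|dz|^2$ in a holomorphic coordinate $z=x+iy$.

Identify $\HH=\C\oplus\C j$ with $\C^2$, the scalars acting on the left. Right multiplication by $G'$ is a unitary map with eigenspaces
\[
\ell=\{v:vG'=iv\},\qquad \ell^\perp=\{v:vG'=-iv\}.
\]
Both are lines, and $\ell(Ip)=\ell(p)^\perp$ for $p\in\tS$. For any $\HH$-valued map $X$,
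\[
X_y+X_xG'=(\partial X\,G'+i\,\partial X)+(\bar\partial X\,G'-i\,\bar\partial X),
\]
where $\partial=\partial/\partial z$. The first summand lies in $\ell$ and the second in $\ell^\perp$. Therefore
\begin{equation}\label{CR}
\D X=0\iff\bar\partial X\in\ell\ \text{ and }\ \partial X\in\ell^\perp .
\end{equation}
In the same way, $F_y=F_xG'$ gives $\partial(aF)\in\ell$ for all $a\in\HH$. Write $F=w_1+w_2j$ and take $a=1,j$. We find that $\ell$ is spanned by the rows of
\[
M=\begin{pmatrix}\partial w_1&\partial w_2\\-\partial\bar w_2&\partial\bar w_1\end{pmatrix}.
\]
This matrix is holomorphic, of rank one, and of norm $\lambda^{1/2}$. So $\ell$ is a holomorphic map $\tS\to\PP^1$.

The matrix attached to $\bar F$ is the adjugate of $M$. The corresponding line is
\[
\ell'=\{v:vG=-iv\}=\{v:vM=0\}.
\]
Neither $\ell$ nor $\ell'$ is constant, since $I$ takes each to its orthogonal complement. In particular \emph{$dG$ and $dG'$ have rank two outside a discrete set}.

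Set $L=\C^2/\ell$ and $L'=\C^2/\ell'$, with the quotient metrics. Give the canonical bundle the norm $|dz|=\lambda^{-1/2}$. Then the multiplication
\begin{equation}\label{mult}
L'\otimes L\longrightarrow K_{\tS},\qquad u\cdot v=\det(uM,v)\,dz,
\end{equation}
is a holomorphic isometry.
\end{say}

\begin{lemma}\label{dict}
The map $X\mapsto\sigma=X\bmod\ell$ is a bijection from smooth maps $\Sigma\to\HH$ to smooth sections of $L$ on $\tS$. It satisfies $|X|^2=|\sigma|^2+|\sigma|^2\circ I$, and $\D X=0$ if and only if $\sigma$ is holomorphic. The same holds over any open subset of $\Sigma$.
\end{lemma}

\begin{proof}
The first two assertions follow from the orthogonal decomposition $\C^2=\ell(p)\oplus\ell(Ip)$. The two conditions in \eqref{CR} say that $\bar\partial\sigma$ vanishes at $p$ and at $Ip$ respectively.
\end{proof}

\section{Surfaces of finite total curvature in $\R^4$}

\begin{say}
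Let $F$ be complete and of finite total curvature. By Chern and Osserman \cite{CO}, $\tS$ is a compact Riemann surface $S$ minus finitely many points, and $M\,dz$ is meromorphic on $S$. At each puncture it has a pole of order $m+1\geq2$, where $m$ is the \emph{multiplicity} of the end.

The involution $I$ extends to $S$. It acts freely there, since an antiholomorphic involution has no isolated fixed point. So $\Sigma$ is the closed surface $S/I$ minus $r$ points, and each end of $\Sigma$ has two preimages.

The maps $\ell,\ell'$ extend holomorphically to $S$. Hence $L$, $L'$ and the normal bundle extend too. By \eqref{mult}, $L'\otimes L\cong K_S(P)$, where $P$ is the polar divisor of $M\,dz$. Riemann--Roch then gives
\begin{equation}\label{RR}
h^0(S,L)+h^0(S,L')\geq\deg P=2\sum_{j=1}^r(m_j+1).
\end{equation}
\end{say}

\begin{lemma}\label{count}
Both $h^0(S,L)$ and $h^0(S,L')$ are at most $2\Ind(F)+2$.
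\end{lemma}

\begin{proof}
It is enough to treat $L$. The form \eqref{QV} depends only on the conformal structure and the Gauss map. So it extends to sections of the normal bundle over $S/I$. After choosing a smooth conformal metric on $S/I$, it is the form of a self-adjoint operator of Laplace type. Let $\mathcal N$ be the sum of the negative eigenspaces.

Choose logarithmic cut-off functions $\varphi_n\in C_c^\infty(\Sigma)$ with $0\leq\varphi_n\leq1$, $\varphi_n\to1$ pointwise and $\int|d\varphi_n|^2\,dA\to0$. Then $\varphi_nV\to V$ in $W^{1,2}(S/I)$ for every smooth $V$. In particular $\dim\mathcal N\leq\Ind(F)$.

As in Lemma \ref{dict}, $H^0(S,L)$ is a space $\mathcal H$ of smooth maps $X:S/I\to\HH$ satisfying $\D X=0$ on $\Sigma$. Its real dimension is $2h^0(S,L)$. For $X\in\mathcal H$ we have $|\D(\varphi_nX)|=|X|\,|d\varphi_n|$. Applying Lemma \ref{sum} to $\varphi_nX$ and letting $n\to\infty$ gives
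\[
\sum_aQ\big((aX)^N\big)=0 .
\]

Let $\mathcal H_0\subset\mathcal H$ be the subspace where all four fields $(aX)^N$ are orthogonal to $\mathcal N$. Its codimension is at most $4\dim\mathcal N$. For $X\in\mathcal H_0$ every term of the sum is nonnegative, hence zero. So each $(aX)^N$ lies in the kernel of the operator, and $Q(aX,W)=0$ for all $W\in C_c^\infty(\Sigma,\HH)$.

Lemma \ref{jacobi} now gives $dG\wedge a\,dX=0$. By Lemma \ref{inj} and \ref{bundles}, $dX$ vanishes on a dense set, so $X$ is constant. Thus $\dim\mathcal H_0\leq4$ and $2h^0(S,L)\leq4\Ind(F)+4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{index}]
The first inequality follows from \eqref{RR} and Lemma \ref{count}. For the second we must exclude the case $r=m_1=1$. In that case, in a coordinate at the end,
\[
F=\re(c/z)+c'\log|z|+O(1),\qquad c\in\C^4,\quad c'\in\R^4 .
\]
There is only one end, so the divergence theorem gives $c'=0$. The components of $F$ orthogonal to the real and imaginary parts of $c$ are then bounded harmonic functions, hence constant. So $F$ immerses $\Sigma$ in a plane, which is impossible since $\Sigma$ is non-orientable.
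\end{proof}

\section{Surfaces of finite genus in $\R^4$}

In this section we show that, under the hypotheses of Theorem \ref{precise} (1), stability would force finite total curvature. The first two lemmas use neither completeness nor finiteness of the genus. Fix a relatively compact coordinate disc $B\subset\Sigma$ on which $dG$ and $dG'$ have rank two, and a point $p\in B$.

\begin{lemma}\label{solve}
Assume that $F$ is stable. If $\rho\in C_c^\infty(B,\HH)$ and $\int\rho\,dA=0$, there is a smooth $U\in L^2(\Sigma,\HH)$ with $\D'U=\rho$.
\end{lemma}

\begin{proof}
Since $\rho$ has integral zero, there is an $\HH$-valued $1$-form $\eta$, compactly supported in $B$, such that $\int\la X,\rho\ra\,dA=\int\la dX,\eta\ra\,dA$ for all $X$. By Lemma \ref{inj} the bundle map $\xi\mapsto(dG\wedge a\xi)_a$ is injective over $B$, so its adjoint is surjective. Hence there are $W^a\in C_c^\infty(B,\HH)$, independent of $X$, with
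\[
\int\la X,\rho\ra\,dA=\sum_a\int\la dG\wedge a\,dX,W^a\ra .
\]
Let $X$ have compact support. Since $Q\geq0$, the Cauchy--Schwarz inequality and Lemma \ref{sum} give
\[
Q(aX,W^a)^2\leq Q(aX)\,Q(W^a)\leq2\,Q(W^a)\,\|\D X\|_{L^2}^2 .
\]
Together with Lemma \ref{jacobi} this yields
\[
\Big|\int\la X,\rho\ra\,dA\Big|\leq C_\rho\|\D X\|_{L^2}.
\]
By the Riesz theorem there is $U\in L^2$ with $\int\la\D X,U\ra\,dA=-\int\la X,\rho\ra\,dA$ for all $X\in C_c^\infty(\Sigma,\HH)$. By \eqref{adj}, $\D'U=\rho$ in the weak sense. Elliptic regularity shows that $U$ is smooth.
\end{proof}

\begin{lemma}\label{mero}
Assume that $F$ is stable. There are nonzero meromorphic sections $u$ of $L'$ and $v$ of $L$ on $\tS$, with poles only over $p$, which are square integrable outside the preimage of $B$.
\end{lemma}

\begin{proof}
Fix $\chi\in C_c^\infty(B)$ equal to $1$ near $p$. By Lemma \ref{dict}, a meromorphic section of $L'$ over the preimage of $B$, with poles only over $p$, corresponds to a solution $U_0$ of $\D'U_0=0$ on $B\setminus\{p\}$. The function $\rho=\D'(\chi U_0)$ vanishes in a punctured neighbourhood of $p$, so it extends to an element of $C_c^\infty(B,\HH)$.

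The principal parts form a space of infinite dimension, while $\int\rho\,dA=0$ imposes four real linear conditions. So we can choose $U_0$ with an actual pole and with $\int\rho\,dA=0$. Let $U$ be given by Lemma \ref{solve}. Then $\chi U_0-U$ is annihilated by $\D'$ on $\Sigma\setminus\{p\}$, and the corresponding section $u$ has the required properties. Replacing $F$ by $\bar F$ gives $v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{precise} (1)]
Suppose that $F$ is stable. The surface $\tS$ is complete and of finite genus, and it has countably many ends or is parabolic.

Choose a smooth compact domain in $\tS$, containing the preimage of $\bar B$ in its interior, whose complementary components are planar, unbounded, and have connected boundary. There are finitely many such components. By Koebe's theorem a planar Riemann surface is biholomorphic to a plane domain. Apply it to a component enlarged by a collar. The component becomes $\Omega\setminus E$, where $\Omega\subset\C$ is a smooth bounded Jordan domain and $E\subset\Omega$ is compact. A path in $\Omega\setminus E$ tending to $E$ is divergent in $\tS$.

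Take $u,v$ as in Lemma \ref{mero}, and write the nonzero $1$-form $u\cdot v$ as $f\,dz$ on $\Omega\setminus E$. Since \eqref{mult} is an isometry,
\begin{equation}\label{L1}
\int_{\Omega\setminus E}|f|\,\lambda^{1/2}\,dx\,dy=\int_{\Omega\setminus E}|u|\,|v|\,dA<\infty .
\end{equation}

\smallskip
\emph{Step 1: $f$ extends holomorphically to $\Omega$.}
By completeness there are $\varphi_n\in C_c^\infty(\tS)$ with $|d\varphi_n|\leq1$, equal to $1$ on any given compact set for large $n$. Fix $w\in\Omega\setminus E$ and apply the Cauchy--Pompeiu formula to $\varphi_nf$, extended by zero on $E$. For large $n$,
\[
\Big|f(w)-\frac1{2\pi i}\oint_{\partial\Omega}\frac{f(z)\,dz}{z-w}\Big|\leq C_w\int_{\Omega\cap\operatorname{supp}d\varphi_n}|f|\,\lambda^{1/2}\,dx\,dy .
\]
The right hand side tends to zero by \eqref{L1}. So the Cauchy integral extends $f$.

\smallskip
\emph{Step 2: $E$ is totally disconnected.}
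Almost every horizontal line avoids the zeros of the extended function $f$. By \eqref{L1}, $|f|\lambda^{1/2}$ is integrable along almost every horizontal line. Suppose that a line with both properties meets $E$. A short segment ending from the left at its leftmost point in $E$ is then a divergent path of finite length. This contradicts completeness. The same argument applies to vertical lines. So both coordinate projections of $E$ have measure zero, which proves the claim.

\smallskip
\emph{Step 3: $\ell$ and $\ell'$ extend holomorphically to $\Omega$.}
By Step 2 the points of $E$ are distinct ends of $\tS$. So $E$ is countable or, in the parabolic case, of logarithmic capacity zero. In both cases it has capacity zero. A square integrable holomorphic function extends across a compact set of capacity zero \cite[\S VI]{Ca}.

Let $b_1,b_2$ be the sections of $L$ given by the standard basis of $\C^2$, and write $u\cdot b_s=g_s\,dz$. Since $|b_s|\leq1$,
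\[
\int_{\Omega\setminus E}|g_s|^2\,dx\,dy\leq\int_{\Omega\setminus E}|u|^2\,dA<\infty .
\]
So $g_1$ and $g_2$ extend, and $b_1/b_2=g_1/g_2$ is meromorphic on $\Omega$. This function is the map $\ell$ in an affine coordinate on $\PP^1$. Using $v$ instead of $u$ we treat $\ell'$.

\smallskip
By \eqref{mult}, the curvature form of $\tS$ is a constant multiple of the sum of the pull-backs of the Fubini--Study form by $\ell$ and $\ell'$. By Step 3 it is integrable. So $F$ has finite total curvature, and Theorem \ref{index} contradicts stability.
\end{proof}

\section{Examples in $\R^5$ and $\R^6$}

In this section $\zeta=t+i\theta$ with $\theta\in\R/2\pi\mathbb Z$, and $I(t,\theta)=(-t,\theta+\pi)$. The quotient of an annulus $\{|t|<T\}$ by $I$ is a M\"obius band. Its variations are the $I$-invariant variations of the annulus. Norms of differentials, Laplacians and integrals are taken for the flat metric $dt^2+d\theta^2$. This is harmless, since $q(dY)\,dA$ is conformally invariant.

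\subsection{The example in $\R^5$}

We use a criterion which reduces stability to a scalar inequality.

\begin{lemma}\label{twistor}
Let $F$ be a conformal minimal immersion of an annulus in $\R^5$, and let $e$ be a unit normal field. Let $J$ be a field of orthogonal complex structures on $e^\perp$, extended by $Je=0$. Assume that
\begin{gather}
\tag{A} JF_t=F_\theta,\qquad Je_t=-e_\theta,\\
\tag{B} \la(dJ)v,w\ra=0\quad\text{for all }v,w\perp e,\\
\tag{C} \Delta e=-|de|^2e .
\end{gather}
Then for every compactly supported $Y$ the function $y=\la Y,e\ra$ satisfies
\[
Q(Y)\geq\int\big(|dy|^2-|de|^2y^2\big).
\]
\end{lemma}

\begin{proof}
By (A) the tangential term in \eqref{q} is $2\la JY_t^T,Y_\theta^T\ra$. The orthogonal complement of $e$ in the normal space is $J$-invariant, and there we use $|v|^2+|w|^2\geq2\la Jv,w\ra$. Set $\eta=\la Y,de\ra$, so that $\la dY,e\ra=dy-\eta$. We obtain
\begin{equation}\label{wirt}
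Q(Y)\geq\int\big(|dy-\eta|^2+2\la JY_t,Y_\theta\ra\big).
\end{equation}
Condition (B) and the identity $Je=0$ give, for all $v,w$,
\[
\la(dJ)v,w\ra=\la w,e\ra\la J\,de,v\ra-\la v,e\ra\la J\,de,w\ra .
\]
Integrating by parts, and using $Je_t=-e_\theta$ and $Je_\theta=e_t$, we find
\begin{align*}
\int2\la JY_t,Y_\theta\ra&=\int\big(\la J_\theta Y,Y_t\ra-\la J_tY,Y_\theta\ra\big)\\
&=\int\big(\la dy-\eta,\eta\ra-y\,\la de,dY\ra\big).
\end{align*}
By (C) we have $\la de,dY\ra=\operatorname{div}\eta+|de|^2y$. So the last integral equals
\[
\int\big(2\la dy,\eta\ra-|\eta|^2-|de|^2y^2\big).
\]
Substituting in \eqref{wirt} proves the lemma.
\end{proof}

\medskip\noindent\textbf{Example 1.}
Identify $\R^5$ with the traceless symmetric $3\times3$ matrices, with $\la v,w\ra=\operatorname{tr}(vw)$. Extend inner products complex bilinearly. On the annulus $|t|<1/2$ set
\begin{gather*}
\nu=(\sinh\zeta,\,-i\cosh\zeta,\,1),\qquad \psi=\nu\otimes\nu,\\
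f=\sum_{k\geq1}n_k\exp(-n_k/2)\cosh(n_k\zeta),\qquad n_k=3^{2^k},\\
\Phi=f\psi+\psi' .
\end{gather*}
The series converges locally uniformly. As Laurent series in $\exp\zeta$, the function $\psi$ involves only exponents of modulus at most $2$, and $f$ only exponents of modulus at least $9$. So $\Phi$ has no constant term. Let $\Psi$ be its primitive with respect to $\zeta$ without constant term, and put $F=\re\Psi$.

\begin{proof}[Proof of Theorem \ref{precise} (2)]
\emph{Minimality.}
Consider the unit vector
\[
\mathbf n=(-\cos\theta,-\sin\theta,\sinh t)/\cosh t .
\]
One checks that
\[
\la\nu,\nu\ra=\la\nu,\mathbf n\ra=0,\qquad\la\nu',\nu'\ra=1,\qquad\mathbf n_t+i\mathbf n_\theta=\nu/\cosh^2t .
\]
Hence $\nu'\equiv\pm\mathbf n$ modulo $\nu$. So for every $\zeta$ the vectors $\psi,\psi'$ form a basis of the isotropic plane
\[
\mathcal W=\operatorname{span}(\nu\otimes\nu,\ \nu\otimes\mathbf n+\mathbf n\otimes\nu)\subset\C^5 .
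\]
Therefore $\la\Phi,\Phi\ra=0$, and $|\Phi|\geq c(1+|f|)$ on $|t|<1/2$ for some $c>0$. Since $F_t-iF_\theta=\Phi$, the map $F$ is a conformal minimal immersion.

\emph{Invariance.}
For a holomorphic function $g$ write $g^*=\overline{g\circ I}$, so that $(g^*)'=-(g')^*$. We have $\nu^*=\nu$. We also have $f^*=-f$, because the $n_k$ are odd. Hence $\Phi^*=-\Phi$ and $\Psi^*=\Psi$. So $F\circ I=F$, and $F$ descends to the M\"obius band.

\emph{Completeness.}
Consider the region $1/n_k\leq1/2-|t|\leq2/n_k$. There the $k$-th term of $f$ has modulus at least $(\frac12\exp(-2)-o(1))\,n_k$. The earlier terms contribute $O(\sqrt{n_k})$. The later terms contribute at most $\sum_{j>k}n_j\exp(-\sqrt{n_j})=o(1)$. So $|f|\geq n_k/20$ on this region for large $k$. A divergent path crosses all but finitely many of these regions, and each crossing has length bounded below independently of $k$.

\emph{Stability.}
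The unit vector $e=\sqrt{3/2}\,(\mathbf n\otimes\mathbf n-\frac13\mathrm{Id})$ is orthogonal to $\mathcal W$. So it is normal to $F$, and $e^\perp\otimes\C=\mathcal W\oplus\overline{\mathcal W}$. Let $J$ act as $i$ on $\mathcal W$ and as $-i$ on $\overline{\mathcal W}$.

Both $F_t-iF_\theta$ and $e_t+ie_\theta$ lie in $\mathcal W$, which is condition (A).

Differentiating $\la\psi,\psi'\ra=\la\psi',\psi'\ra=0$ shows that $\psi''$ lies in $\mathcal W^\perp=\mathcal W\oplus\C e$. So for any section $w$ of $\mathcal W$, the form $(dJ)w=(i-J)\,dw$ takes values in $\C e$. This gives (B).

The components of $e$ are spherical harmonics of degree two composed with the conformal map $\mathbf n$. So $\Delta e=-6e/\cosh^2t$. Since $|e|=1$, this gives (C), with $|de|^2=6/\cosh^2t\leq6$.

On $|t|<1/2$ we have $\int y_t^2\geq\pi^2\int y^2$ for compactly supported $y$. As $\pi^2>6$, Lemma \ref{twistor} shows that the annulus is stable. Hence so is the M\"obius band.
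\end{proof}

\subsection{The example in $\R^6$}\mbox{}

\medskip\noindent\textbf{Example 2.}
For $t\in\R$ let $F=(F^1,F^2,F^3)$, where $F^p=R_p(t)e^{ip\theta}$ and
\[
R_1=\sinh t,\qquad R_2=\tfrac1{\sqrt2}\cosh2t,\qquad R_3=\tfrac13\sinh3t .
\]
This map is harmonic, proper and $I$-invariant. The numbers $\epsilon_p=R_p'^2-p^2R_p^2$ are $1,-2,1$, and their sum is zero. So $F$ is a conformal immersion, with conformal factor $\lambda=\sum p^2R_p^2>0$.

The first component determines $(t,\theta)$ up to $I$ when $t\neq0$. On $t=0$, where it vanishes, the second component does. So the M\"obius band is embedded. Its Gauss map is rational in $e^\zeta$, so the total curvature is finite.

Fix $T>0$ and set
\[
w_p=p^2R_p(T)^2,\qquad
D_m=\begin{cases}m\tanh mT&m\text{ even},\\ m\coth mT&m\text{ odd}.\end{cases}
\]
Then $D_{-m}=D_m$ and $D_p=R_p'(T)/R_p(T)$. The following lemma is proved in the appendix.

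\begin{lemma}\label{ineq}
We have $D_1-2D_2+D_3>0$, and for every $k\geq1$
\[
c_k:=\sum_{p=1}^3w_p\,(D_{p+k}+D_{p-k}-2D_p)\geq0 .
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{precise} (3)]
Let $V$ be an $I$-invariant normal field with compact support in $|t|<T$. Unmarked integrals are over $|t|\leq T$. Set
\[
\mathsf a(Y)=\la Y_t,F_t\ra-\la Y_\theta,F_\theta\ra,\qquad
\mathsf b(Y)=\la Y_t,F_\theta\ra+\la Y_\theta,F_t\ra .
\]
Then \eqref{q} reads
\[
q(dY)\,dA=\big(|dY|^2-(\mathsf a(Y)^2+\mathsf b(Y)^2)/\lambda\big)\,dt\,d\theta .
\]

\smallskip
\emph{Step 1: reparametrization.}
Put $f_1=\mathsf a(V)/\lambda$ and $f_2=\mathsf b(V)/\lambda$. Solve $\Delta\alpha=-(f_1)_t-(f_2)_\theta$ with $\alpha=0$ on $t=\pm T$. The form
\[
-(\alpha_\theta+f_2)\,dt+(\alpha_t+f_1-\kappa)\,d\theta
\]
is closed, and for a suitable constant $\kappa$ it equals $dh$ for some function $h$. By uniqueness $\alpha\circ I=-\alpha$, and then $h\circ I=h$. The field $Y=V+\alpha F_t+hF_\theta$ is $I$-invariant and satisfies
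\[
\mathsf a(Y)=\lambda(f_1+\alpha_t-h_\theta)=\kappa\lambda,\qquad
\mathsf b(Y)=\lambda(f_2+h_t+\alpha_\theta)=0 .
\]

The flow $\phi_\varepsilon$ of $\alpha\partial_t+h\partial_\theta$ preserves the annulus. So $(F+\varepsilon V)\circ\phi_\varepsilon$ has the same area as $F+\varepsilon V$. Its initial velocity is $Y$, and its initial acceleration on the boundary is $h(hF_\theta)_\theta$. By the first variation formula the acceleration contributes only a boundary term. At $t=T$ we have $\la F_{\theta\theta},F_t\ra=-\sum w_pD_p$, and the two boundary circles contribute equally. Writing $h(T,\theta)=\sum h_ke^{ik\theta}$, we get
\begin{equation}\label{douglas}
Q(V)=\int|dY|^2-\kappa^2\int\lambda-4\pi\sum_{p,k}w_pD_p|h_k|^2 .
\end{equation}

\smallskip
\emph{Step 2: the harmonic part.}
Write $Y=Y'+Y''$, with $Y'$ harmonic and $Y''=0$ on the boundary. Then $\int|dY|^2=\int|dY'|^2+\int|dY''|^2$. The $I$-invariant harmonic function equal to $e^{im\theta}$ on $t=T$ has Dirichlet integral $4\pi D_m$. Since $Y'=hF_\theta$ on the boundary,
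\[
\int|dY'|^2=4\pi\sum_{p,k}w_pD_{p+k}|h_k|^2 .
\]
Only the $p$-th Fourier mode of the $p$-th component of $Y'$ contributes to $\int\mathsf a(Y')$. These modes form the field $h_0F_\theta$, and $\mathsf a(F_\theta)=0$. Hence $\int\mathsf a(Y')=0$, and so $\int\mathsf a(Y'')=\kappa\int\lambda$.

\smallskip
\emph{Step 3: the remaining part.}
The field
\[
H=tF_t-T\,(D_1F^1,D_2F^2,D_3F^3)
\]
vanishes on the boundary and satisfies $\Delta H=F_{tt}-F_{\theta\theta}$. So $\int\mathsf a(Z)=\int\la dZ,dH\ra$ for every $Z$ vanishing on the boundary. Taking $Z=Y''$ and $Z=H$ gives
\[
\int\la dY'',dH\ra=\kappa\int\lambda,\qquad
\int|dH|^2=\int\lambda-4\pi T^2\sum_p\epsilon_pD_p .
\]
From $\int|dY''-\kappa\,dH|^2\geq0$ we deduce
\[
\int|dY''|^2\geq\kappa^2\int\lambda+4\pi T^2\kappa^2(D_1-2D_2+D_3).
\]

Insert Steps 2 and 3 in \eqref{douglas} and use $|h_{-k}|=|h_k|$. The result is
\[
Q(V)\geq4\pi T^2\kappa^2(D_1-2D_2+D_3)+4\pi\sum_{k\geq1}c_k|h_k|^2 ,
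\]
which is nonnegative by Lemma \ref{ineq}.
\end{proof}

\section*{Appendix}

We prove Lemma \ref{ineq}. The first inequality holds because $D_1>1$, $D_2<2$ and $D_3>3$. For the $c_k$, note that $D_m$ increases with $|m|$ within each parity class. We distinguish three cases.

\begin{enumerate}
\item \emph{$k$ even.} The function $s\mapsto s\coth sT$ is convex on $\R$, so the terms $p=1,3$ of $c_k$ are nonnegative. The term $p=2$ is nonnegative because $D_{2+k}\geq D_4\geq2D_2$.

\item \emph{$k=1$.} Put $x=\cosh2T>1$ and $s=\sinh2T$. Then
\begin{gather*}
w_1=\frac{x-1}2,\qquad w_2=2x^2,\qquad w_3=\frac{(x-1)(2x+1)^2}2,\\
D_1=\frac s{x-1},\qquad D_2=\frac{2s}x,\\
D_3=\frac{3s(2x-1)}{(x-1)(2x+1)},\qquad D_4=\frac{8sx}{2x^2-1}.
\end{gather*}
When these are substituted in $c_1/s$, the polynomial parts cancel. What remains is
\[
\frac{c_1}s=\frac{10x+2}{2x^2-x-1}-\frac{4x+2}{2x^2-1}-\frac2x>\frac{6x}{2x^2-1}-\frac2x>0 .
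\]

\item \emph{$k\geq3$ odd.} We claim that $D_{p+k}+D_{p-k}\geq D_{p+1}+D_{p-1}$. For $p=1,2$ this follows from monotonicity. For $p=3$ it follows from
\[
D_{3+k}\geq6\tanh6T\geq4\tanh4T+2\tanh2T .
\]
Hence $c_k\geq c_1>0$. \qed
\end{enumerate}

\end{document}
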